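\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\def\Z{\mathbb Z}
\def\PP{\mathbf P}
\def\EE{\mathbf E}
\def\eps{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}

\title{Diffusive limit for the myopic (or ``true'') self-avoiding walk\\
at every repulsion strength, in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Amit, Parisi and Peliti predicted in 1983 that their \emph{true self-avoiding walk} is diffusive above two dimensions, however strong the repulsion. We prove this in all sufficiently high dimensions, for the original discrete-time walk started from zero local time. There is a $d_0$ such that, for every $d\ge d_0$ and every repulsion strength $\beta\in(0,\infty]$, the walk on $\Z^d$ is transient, has linear range and converges to a non-degenerate Brownian motion. The case $\beta=\infty$ is the walk which always moves to a least visited neighbour. The same $d_0$ works for all non-increasing weight functions, with site or bond repulsion. The proof uses no invariant measure, no ellipticity and no polynomial bound on trapping times.
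\end{abstract}

\section{Introduction and background}

\subsection{Background}

Fix a non-increasing \emph{weight function} $w:\{0,1,2,\dots\}\to(0,\infty)$. Let $n\mapsto X_n$ be the nearest neighbour walk on $\Z^d$ with $X_0=0$ and
\begin{equation}\label{law}
\PP\big(X_{n+1}=y\bigm|X_0,\dots,X_n\big)
=\frac{w(\ell_n(y))}{\sum_{y'\sim X_n}w(\ell_n(y'))},\qquad y\sim X_n,
\end{equation}
where $\ell_n(y):=\#\{0\le j\le n:X_j=y\}$. The model of Amit, Parisi and Peliti \cite{APP} has $w(j)=e^{-\beta j}$. We include its limit $\beta=\infty$, in which the walk chooses uniformly among its least visited neighbours. We also include the versions with \emph{bond repulsion} \cite{T95}, in which $\ell_n(y)$ is replaced by the number of crossings of the edge $\{X_n,y\}$. Any of these processes is called a \emph{myopic self-avoiding walk} (MSAW).

The physics literature \cite{APP,OP,PP} makes the following predictions for all $\beta>0$.
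\begin{itemize}
\item[--] In $d=1$ the displacement is of order $n^{2/3}$.
\item[--] In $d=2$ it exceeds $n^{1/2}$ by a power of $\log n$.
\item[--] In $d\ge3$ it is of order $n^{1/2}$, with a Brownian scaling limit.
\end{itemize}

In $d=1$, Ray--Knight methods give limit theorems for some versions of the model \cite{T95,TW,KMMP}. Recurrence and transience on trees are treated in \cite{Ng}. In $d=2$ there are superdiffusive bounds \cite{TV} and a weak coupling limit \cite{CG} for the related Brownian polymer in its stationary regime.

In $d\ge3$ the closest work is that of Horv\'ath, T\'oth and Vet\H o \cite{HTV,HTV2}. They consider a continuous-time version whose initial local times are random, sampled from a gradient Gibbs measure. This makes the environment seen from the walker stationary. They obtain diffusive bounds and, for a special class of rates, a central limit theorem by Kipnis--Varadhan theory. The Gibbs measure is singular with respect to all finitely supported profiles, so this approach gives no information on the walk \eqref{law}. We know of no published proof of transience for that walk in any dimension $d\ge3$.

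Here we treat the walk \eqref{law} itself, with no restriction on the strength of the repulsion, when $d$ is large.

\subsection{Formal setup and results}

Set $D:=1000$ and $p:=D-5$; these values are far from optimal. For $d\ge D$, choose $D$ disjoint blocks of $\lfloor d/D\rfloor$ coordinates each. Let $\pi:\Z^d\to\Z^D$ be the map that sums the coordinates in each block, and put
\[
Y_n:=\pi(X_n).
\]
We write $|\cdot|$ for the Euclidean norm, $B(z,r)$ for closed Euclidean balls in $\Z^D$, and $\mathcal R_n:=\#\{X_0,\dots,X_n\}$.

\begin{proposition}\label{prop:hit}
There are absolute constants $d_0$ and $K_0$ such that, for every MSAW in dimension $d\ge d_0$, every $v\in\Z^D$ and every integer $R\ge1$,
\[
\PP\big(Y\text{ visits $v$ at or after the first time that }|Y|\ge R\big)\le K_0\,(R+|v|)^{-p}.
\]
\end{proposition}

The process $Y$ leaves every ball (Lemma \ref{lem:occ}). Letting $R\to\infty$ therefore gives the following.

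\begin{corollary}
Every MSAW in dimension $d\ge d_0$ is transient: $|X_n|\to\infty$ almost surely.
\end{corollary}

Our main result is the diffusive limit.

\begin{theorem}\label{thm:main}
For every MSAW in dimension $d\ge d_0$ there are $\sigma,\varrho\in(0,\infty)$ such that:
\begin{enumerate}
\item[(1)] $n^{-1}\EE(e\cdot X_n)^2\to\sigma^2$ for every unit vector $e$;
\item[(2)] the process $t\mapsto N^{-1/2}X_{\lfloor Nt\rfloor}$ converges in law, for the topology of locally uniform convergence, to $\sigma$ times a standard $d$-dimensional Brownian motion;
\item[(3)] $\mathcal R_n/n\to\varrho$ almost surely.
\end{enumerate}
\end{theorem}

\noindent{\bf Remarks.}

\paragraph{(1)}
The threshold $d_0$ does not depend on $w$. We do not compute it, and we prove nothing about $3\le d<d_0$.

\paragraph{(2)}
The nearest methods are those of Elboim and Sly \cite{ES} for the interchange process and of Elboim and Kozma \cite{EK} for weakly once-reinforced walk in $d\ge6$. From them we take the idea of restarting the walk at times when its past is locally sparse, and of deducing the limit theorem by concatenation. From \cite{EK} we also take the idea that a dense set has large capacity, and so cannot be built without offering many chances to escape. The continuity argument of Section \ref{s:hit} is of the kind used with the lace expansion \cite{Sl}. Cut times of a fixed-dimensional component of a high-dimensional walk were used in \cite{BSZ}.

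\paragraph{(3)}
In \cite{EK} the interaction is uniformly small, and the walk leaves any box in polynomial time. Neither property is available here. The rule $\beta=\infty$ can be deterministic on visited ground, and on some graphs it needs superpolynomial time to get out of a visited region \cite{KSL}.

We use instead that repulsion from the past only \emph{helps} the walk to follow a path avoiding the past. All geometry is done in $\Z^D$, where the constants do not depend on $d$ and distance is measured instead of time. A Peierls argument shows that the parts of $\Z^D$ from which escape is difficult have small components. Real time enters only in the last section, where very strong bounds on the size of traps make up for an exponential bound on their depth.

\section{Basic constructions}

\subsection{Attempts}

We use three properties of the transition rule.
\begin{itemize}
\item[(R1)] It is invariant under translations and signed permutations of the coordinates.
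\item[(R2)] Of two neighbours, one with smaller or equal local time is at least as likely to be chosen. In particular, each unvisited neighbour has probability at least $1/2d$.
\item[(R3)] Raising the local times of the other neighbours does not lower the probability of a given neighbour.
\end{itemize}
For bond repulsion, the local time of a neighbour means that of the edge leading to it.

\begin{lemma}\label{lem:attempt}
Let $\tau$ be a stopping time. One can continue $X$ after $\tau$ jointly with a copy $V$ of the walk, independent of the past, so that $X_{\tau+j}=X_\tau+V_j$ before the first $j\ge1$ with $X_\tau+V_j\in\{X_0,\dots,X_\tau\}$. The same $V$ can be used for two walks at once.
\end{lemma}

\begin{proof}
Before that time, the local times seen by $X$ and by $X_\tau+V$ agree off the old range, and on it those of $X$ are at least as large. By (R3), each neighbour outside the old range is at least as likely for $X$ as for $X_\tau+V$. Let $X$ follow $V$ when $V$ chooses such a neighbour. Otherwise draw the step of $X$ from the remaining probability mass.
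\end{proof}

We call this an \emph{attempt}. In all our constructions each step has its correct conditional law given everything revealed so far, and stopping times refer to this larger filtration.

In the same way, (R2) lets $X$ follow a simple random walk on $\Z^d$ until the latter intersects itself. Within $t$ steps that happens with probability at most $t^2/d$. Consequently:
\begin{itemize}
\item[(S)] for fixed $t$, the law of $(Y_0,\dots,Y_t)$ tends to that of simple random walk on $\Z^D$ as $d\to\infty$, uniformly over all MSAWs.
\end{itemize}
By (R1), the law of $Y$ is invariant under the signed permutations of $\Z^D$.

\subsection{Occupation of neighbouring sites}

Let $N_n(v):=\#\{0\le j\le n:Y_j=v\}$. We say that a \emph{jam} occurs at $v\in\Z^D$ at time $n$ if, for some neighbour $v'$ of $v$,
\[
N_n(v')\le d^{1/2}\qquad\text{and}\qquad N_n(v)>16D\big(N_n(v')+d^{1/8}\big).
\]

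\begin{lemma}\label{lem:occ}
Let $d$ be large.
\begin{enumerate}
\item[(a)] The probability that jams occur at all of $q$ given distinct sites is at most $(2De^{-d^{1/8}})^q$.
\item[(b)] For neighbours $v,v'$ and $h\ge1$, with probability at least $1-e^{-h}$ we have $N_n(v)\le10d\,(N_n(v')+h)$ for all $n$. In particular, $Y$ almost surely leaves every finite set.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Fix $v'$. While $N(v')\le d^{1/2}$, a step from $v$ goes to $v'$ with probability at least $(\lfloor d/D\rfloor-d^{1/2})/2d\ge1/4D$. Let $S$ count the steps from $v$ in this period, and let $J$ count those that go to $v'$. Then $\exp(S/8D-J)$ is a supermartingale. At a jam $S\ge N(v)-1$ and $J\le N(v')$, so its value is at least $e^{d^{1/8}}$, and we stop it there.

The supermartingales of distinct sites $v$ never move at the same step, so their product is a supermartingale. Apply the maximal inequality and sum over the choices of $v'$.

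(b) Fix a unit vector $e\in\Z^d$ with $\pi(e)=v'-v$. Call a step from $x\in\pi^{-1}(v)$ \emph{low} if it goes to a neighbour with strictly smaller local time than $x+e$. Each such step raises the local time of that neighbour. So the number of low steps from $x$ is at most $2d$ times the current local time of $x+e$. Summing over $x$ gives at most $4dN_n(v')$ low steps, for sites or bonds.

By (R2), given that a step from $x$ is not low, it goes to $x+e$ with probability at least $1/2d$. Let $S$ count the steps from $v$ that are not low, and let $J\le N(v')$ count those in direction $e$. Then $\exp(S/4d-J)$ is a supermartingale. So with probability at least $1-e^{-h}$ we always have $S\le4d(N(v')+h)$, which gives the inequality.

It follows that if one site is visited infinitely often, then so are all sites.
\end{proof}

\subsection{Killing and the a priori hypothesis}

Let $A_n:=\{Y_0,\dots,Y_n\}$. A \emph{discovery} is a step that enlarges $A_n$. Given $\lambda\in[0,1]$, we toss a coin after each discovery and kill the walk with probability $\lambda$. In Sections \ref{s:calm} and \ref{s:hit} and in the Appendix, all walks are killed in this way. In an attempt, $X$ uses the coins of $V$. This is possible because every discovery of $X$ during the attempt is a discovery of $V$.

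Let $K(\lambda)$ be the least constant for which the bound of Proposition \ref{prop:hit} holds for the killed walk. Fix $K_0\ge2^p$ such that simple random walk on $\Z^D$ satisfies that bound with $K_0/2$. This is possible since its Green function is $O(|v|^{2-D})$.

Throughout Section \ref{s:calm} and the Appendix we assume
\begin{equation}\tag{H}
K(\lambda)\le2K_0 .
\end{equation}
It implies
\begin{equation}\label{green}
\PP(Y\text{ visits }v)\le C|v|^{-p},\qquad
\EE\,\#\big(A_\infty\cap B(0,R)\big)\le CR^5 .
\end{equation}

Until Section \ref{s:clt}, the constants $C,c>0$ depend only on $D$ and $K_0$. We first choose a large power of two $L_0$, then the other named constants, and $d_0$ last. None of them depends on $w$ or $\lambda$.

\section{Calm sites and loss of memory}\label{s:calm}

\subsection{Calm sites}

A \emph{scale} is a power of two $L\ge L_0$. A site $z\in\Z^D$ is \emph{crowded at scale $L$} at time $n$ if
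\[
\#\big(A_n\cap B(z,L)\big)>L^{100}.
\]
It is \emph{calm} at time $n$ if it is not crowded at any scale and no jam has yet occurred in $B(z,L_0)$. A site which is not calm never becomes calm again.

Suppose that $z=Y_\tau$ is calm at time $\tau$, and start an attempt. We say that this \emph{calm attempt fails} at the first $j\ge1$ for which
\[
X_\tau+V_j\in\{X_0,\dots,X_\tau\}\qquad\text{or}\qquad z+\pi(V_j)\in A_\tau\setminus B(z,L_0).
\]

\begin{lemma}\label{lem:calm}
Given the past, a calm attempt ever fails with probability at most $1/10$.
\end{lemma}

\begin{proof}
By \eqref{green}, the second kind of failure has probability at most $C\sum_{L\ge L_0}(2L)^{100}L^{-p}\le1/20$. It remains to consider the old sites of $X$ that lie over $B(z,L_0)$.

Since $z$ is not crowded, $B(z,L_0)$ contains a site not in $A_\tau$. Any other site of the ball is joined to it by a path of at most $CL_0$ steps inside the ball. There has been no jam there, so $N_\tau\le(32D)^{CL_0}d^{1/8}\le d^{1/4}$ throughout the ball. Thus there are at most $CL_0^Dd^{1/4}$ old sites to avoid.

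By (H) and (S) there is a $t_0$, independent of $d$, such that $\pi(V)$ visits $B(0,L_0)$ after time $t_0$ with probability at most $1/40$. Up to time $t_0$, couple $V$ with simple random walk on $\Z^d$. The probability that it hits one of the old sites in this period is at most $(t_0^2+Ct_0L_0^Dd^{1/4})/d\le1/40$.
\end{proof}

\subsection{Coupling with a fresh walk}

We say that the walk is \emph{$k$-regular at $z$} if every self-avoiding lattice path of $k$ steps from $z$ contains a calm site.

\begin{lemma}\label{lem:couple}
There is a $k_0$ with the following property. Let $k\ge k_0$, and let $\tau$ be a stopping time at which $X$ is alive. One can continue $X$ jointly with a copy $X'$ of the walk, independent of the past, in stages at which one or both walks step. Put $Y':=\pi(X')$. Outside an event of conditional probability at most $5^{-k}+\lambda k^{D+2}$, the following statements hold for as long as each walk is $k$-regular at all sites that its projection has visited during the construction.
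\begin{enumerate}
\item[(a)] The current positions satisfy $|Y-Y_\tau-Y'|\le3k^2$, and neither walk is killed without the other.
\item[(b)] $Y$ stays within distance $2k^2$ of $Y_\tau$ up to and including its first discovery after $\tau$.
\item[(c)] Each walk has at most $k$ exceptional periods, and in each of them its projection stays in a ball of radius $k+1$. Outside these periods the walks make identical steps, to sites of $\Z^d$ which are new for one walk if and only if they are new for the other.
\end{enumerate}
\end{lemma}

\begin{proof}
We proceed in rounds. In each round, first run $X$ alone until $Y$ is at a calm site, and then do the same for $X'$. Next make a calm attempt for both walks with one new copy $V$. If it fails for either walk, each of them takes that step according to Lemma \ref{lem:attempt}, and the next round begins.

By Lemma \ref{lem:calm}, there are more than $k$ rounds with probability at most $5^{-k}$. By regularity, the search for a calm site moves a projection by at most $k$. This gives (c) and the distance bound in (a).

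During a calm attempt, $Y$ cannot leave the ball of radius $L_0$ about its starting point without a failure or a discovery. So before its first discovery it moves by at most $k+L_0+2$ per round, which gives (b).

Finally, consider the coins that are not used by both walks. They are tossed in the exceptional periods, or within distance $L_0$ of the start of an attempt. There are at most $Ck(k^D+L_0^D)\le k^{D+2}$ of them. If one of them kills, we include the outcome in the exceptional event and let any surviving walk continue on its own.
\end{proof}

\subsection{Dense regions are small}

The next two propositions are proved together. For $A\subset\Z^D$, define the escape probability
\[
e_A(x):=\PP\big(x+Y_j\notin A\text{ for all $j\ge1$ up to the killing time}\big).
\]

\begin{proposition}\label{prop:peierls}
For every $z\in\Z^D$, every scale $L$ and every $k\ge1$,
\begin{align}
\PP(z\text{ is ever crowded at some scale}\ge L)&\le2\exp(-L^{10}),\label{crowd}\\
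\PP(\text{the walk ever fails to be $k$-regular at }z)&\le\exp(-k^c/2).\label{regular}
\end{align}
\end{proposition}

\begin{proposition}\label{prop:escape}
Let $L$ be a scale with $\lambda\le L^{-80}$. Suppose that a finite set $A\subset\Z^D$ satisfies $\#(A\cap B(z,L))>L^{100}$, and $\#(A\cap B(z,L'))\le(L')^{100}$ for all scales $L'>L$. Then
\[
\sum_{x\in A\cap B(z,3L)}e_A(x)\ge L^{88}.
\]
\end{proposition}

Write $\mathrm P(n)$ for Proposition \ref{prop:peierls} restricted to the times at which the projected range has at most $n$ sites. We deduce $\mathrm P(n)$ from Proposition \ref{prop:escape} at the scales with $L^{100}<n$. We deduce Proposition \ref{prop:escape} at scale $L$ from $\mathrm P(L^{40})$, which involves only smaller scales. So both follow by induction on $L$, and Proposition \ref{prop:peierls} follows on letting $n\to\infty$.

\begin{proof}[Proof of $\mathrm P(n)$]
Let $A$ be the projected range when the walk is killed or reaches $n$ sites.

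\emph{Step 1: a given family of crowded sites.}
Fix a scale $L$ and sites $z_1,\dots,z_q$ at mutual distances greater than $L^3$. Let $E$ be the event that, for each $i$, the largest scale at which $z_i$ is crowded for $A$ equals $L$. We claim that
\begin{equation}\label{family}
\PP(E)\le\exp(-qL^{10}).
\end{equation}
On $E$ the range has more than $qL^{100}$ sites, so we may assume $L^{100}<n$. If $\lambda>L^{-80}$, the probability of surviving that many discoveries already satisfies \eqref{family}. Assume therefore that $\lambda\le L^{-80}$ and that $E$ is not empty.

The balls $B(z_j,L)$ are disjoint, and $z_i$ is not crowded above scale $L$. Hence
\begin{equation}\label{sparse}
\#\{j:|z_j-z_i|\le R\}\le(4R)^{100}\qquad\text{for all $i$ and all }R\ge L.
\end{equation}
Put $U:=\bigcup_iB(z_i,3L)$, and let $x\in U$. By \eqref{green} and \eqref{sparse}, the expected number of sites of $U$ visited by $x+Y$ is at most
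\[
CL^5+C\sum_{L'\ge L^3}(L')^{100}L^D(L')^{-p}\le CL^5,
\]
where $L'$ runs over scales. So $x+Y$ visits more than $L^{25}$ sites of $U$ with probability at most $CL^{-20}$.

Call a site $x\in U$ \emph{promising} if $e_{A_t}(x)\ge L^{-15}$ at the time $t$ of its discovery. Whenever a promising site $x$ is discovered, the walk survives and no attempt is running, we start an attempt. We end it when $x+\pi(V)$ hits $A_t$ at a positive time, or has visited more than $L^{25}$ sites of $U$. Until then $X$ follows $V$. Given the past, the attempt never ends with probability at least $L^{-15}-CL^{-20}\ge L^{-16}$.

On $E$, Proposition \ref{prop:escape} applies to $A$ at each $z_i$. The set $A\cap B(z_i,3L)$ has at most $(4L)^{100}$ sites, so at least $L^{87}$ of them have $e_A(x)\ge L^{-15}$. These sites were promising, because $A_t\subset A$.

Each attempt accounts for at most $L^{25}+2$ promising sites. So on $E$ at least $qL^{60}$ attempts are started, and all but the last one end. This has probability at most $(1-L^{-16})^{qL^{60}-1}$, which proves \eqref{family}. Taking $q=1$ and summing over scales gives \eqref{crowd}.

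\emph{Step 2: paths without calm sites.}
Suppose that a self-avoiding path of $k$ steps from $z$ contains no calm site. Give each of its crowded sites the type $L$, where $L$ is its largest crowded scale. The other sites have a jam within distance $L_0$. They form one further type, for which we put $L=L_0$.

The sum of $1/L$ over all types is less than one, so some type occurs at least $k/L$ times. A ball of radius $L^3$ has at most $L^{3D+1}$ sites. We can therefore select
\[
q:=\lceil k/L^{3D+2}\rceil
\]
sites of this type at mutual distances greater than $L^3$.

List them in their order along the path. Their successive differences, starting from $z$, form a vector in $\Z^{Dq}$ of $\ell^1$ norm at most $k$. So there are at most $(C+Ck/q)^{Dq}\le L^{Cq}$ possible lists. Each list occurs with probability at most $\exp(-qL^{10})$. For crowded sites this is \eqref{family}. For jams it follows from Lemma \ref{lem:occ}(a) and a sum over their positions, since $d$ is large.

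The total probability is at most the sum of $e^{-qL}$ over all types. Since $qL\ge L$ and $qL\ge k^{1/(3D+2)}$, we obtain \eqref{regular}.
\end{proof}

For a Markov chain, Proposition \ref{prop:escape} would follow from a last-exit decomposition. Our walk still remembers its past at the last exit from $A$. We therefore use the last exit from a neighbourhood of $A$, wide enough to absorb the error in Lemma \ref{lem:couple}. The following estimate, proved in the Appendix, is then used to cross that neighbourhood.

\begin{lemma}\label{lem:enter}
There are a constant $C_1$, depending only on $D$, and a constant $\rho_0$ with the following property. Assume $\mathrm P(L^{40})$ and $\lambda\le L^{-80}$. Let $y\in\Z^D$ satisfy $|y|\ge\rho_0$ and $|y|^{C_1+D}\le L$. Then, with probability at least $|y|^{-C_1}$, the walk $Y$ reaches $B(y,|y|/8)$ alive and satisfies $|Y_j-y|<|y|$ at all positive times $j$ until then.
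\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:escape}]
Put $A^\circ:=A\cap B(z,L)$, and let $L_1$ be a large constant. The upper bounds on $A$ and (H) give, for $x\in B(z,3L)$ and $R\ge L$,
\begin{equation}\label{noreturn}
\PP\big(x+Y\text{ hits $A$ after }|Y|\text{ has reached }R\big)\le CR^{100-p}.
\end{equation}

\emph{Case 1: $L\le L_1$.}
Simple random walk on $\Z^D$ started in $A^\circ$ avoids $A\setminus B(z,2L)$ with probability at least $1/2$. Let $G$ be its Green function and $e^0_A$ its escape probability. Decomposing at the last visit to $A$ gives
\[
\tfrac12\#A^\circ\le\sum_{x'\in A\cap B(z,2L)}\ \sum_{x\in A^\circ}G(x,x')\,e^0_A(x')
\le CL^2\sum_{x'\in A\cap B(z,2L)}e^0_A(x').
\]
Use (S) until the exit from a large fixed ball, and \eqref{noreturn} afterwards. This shows that $e_A(x')\ge e^0_A(x')-L_1^{-20}$ when $d$ is large, and the claim follows.

\emph{Case 2: $L>L_1$.}
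Put
\[
\rho:=L^{1/(2C_1+2D)},\qquad k:=\lceil\rho^{1/10}\rceil .
\]
By \eqref{green}, a walk visits more than $L^{40}$ sites of $B(0,3L^2)$ with probability at most $CL^{-30}$. By $\mathrm P(L^{40})$, the conclusions of Lemma \ref{lem:couple} therefore hold, until one of the projections leaves this ball, except with probability $L^{-25}$.

Let $\tau_j$ be the time of the $j$th discovery, with $\tau_0=0$. Fix $x\in A^\circ$, and run $x+Y$ until it leaves $B(z,L^2)$. With probability at least $1/2$, all of the following hold.
\begin{itemize}
\item It makes at most $L^{11}$ discoveries and is not killed. This uses \eqref{green} and $\lambda\le L^{-80}$.
\item It never comes within distance $2\rho$ of $A\setminus B(z,2L)$. This uses \eqref{green} and the upper bounds on $A$.
\item Between $\tau_j$ and $\tau_{j+1}$ it stays within distance $2k^2$ of $x+Y_{\tau_j}$, for every $j$. This uses Lemma \ref{lem:couple}(b).
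\end{itemize}
On this event, let $j-1$ be the last index for which $x+Y_{\tau_{j-1}}$ is within distance $\rho$ of $A$. Then $x+Y_{\tau_j}$ belongs to
\[
\Gamma:=\big\{y:\ \rho<\dist(y,A)=\dist\big(y,A\cap B(z,2L)\big)\le2\rho\big\}.
\]
From time $\tau_j$ until the exit, the walk stays at distance at least $\rho-2k^2$ from $A$.

Let $g(y)$ be the probability that $y+Y$ leaves $B(z,L^2/2)$ alive, keeping at distance at least $3\rho/4$ from $A$ until then. Apply Lemma \ref{lem:couple} at $\tau_j$, separately for each fixed $j\le L^{11}$. The copy $Y'$ is independent of the past, so
\[
\tfrac12\le\sum_{j\le L^{11}}\Big(L^{-25}+\sum_{y\in\Gamma}\PP(x+Y_{\tau_j}=y)\,g(y)\Big).
\]
Now sum over $x\in A^\circ$. For fixed $j$ and $y$ we have $\sum_x\PP(x+Y_{\tau_j}=y)\le1$. Hence
\begin{equation}\label{flux}
\sum_{y\in\Gamma}g(y)\ge\tfrac14L^{89}.
\end{equation}

For $y\in\Gamma$, let $x'\in A\cap B(z,2L)$ be a nearest point of $A$. By Lemma \ref{lem:enter}, with probability at least $(2\rho)^{-C_1}$ the walk from $x'$ reaches $B(y,\rho/4)$ without hitting $A$. At that time apply Lemma \ref{lem:couple} again.

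If the independent copy $Y'$ realizes the event defining $g(y)$, and the coupling succeeds, then the walk from $x'$ travels a distance $L^2/4$ without hitting $A$. Indeed, its distance from $A$ after the restart is at least $3\rho/4-\rho/4-3k^2>0$. With \eqref{noreturn} we obtain
\[
e_A(x')\ge(2\rho)^{-C_1}g(y)-2L^{-25}.
\]
Each $x'$ is used for at most $C\rho^D$ sites $y$, and $\#\Gamma\le C\rho^DL^{100}$. So \eqref{flux} yields
\[
\sum_{x'}e_A(x')\ge c\rho^{-D}(2\rho)^{-C_1}L^{89}-CL^{75}\ge L^{88}.\qedhere
\]
\end{proof}

\section{The hitting bound}\label{s:hit}

We now show that (H) improves itself.

\begin{lemma}\label{lem:boot}
If $d\ge d_0$, $\lambda\in(0,1]$ and $K(\lambda)\le2K_0$, then $K(\lambda)\le K_0$.
\end{lemma}

\begin{proof}
Fix $v$ and $R$, and put $m:=R+|v|$. We first show that the probability in Proposition \ref{prop:hit} is at most $m^{-p}$ whenever $m$ exceeds a constant $m_0$.

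To reach distance $u$ from the origin, the walk must survive $u-1$ coins. So if $m\ge\lambda^{-2}/10$, the probability is at most $Ce^{-c\sqrt m}$. Otherwise, at a cost $Ce^{-c\sqrt m}$, we may stop the walk when $|Y-v|$ exceeds $\lambda^{-2}$.

Put $r:=m^{1/D}$. We also stop the walk if, at some site $z$ with $|z-v|\ge r/2$, it fails to be $k$-regular for $k=\lfloor(|z-v|/2)^{1/10D}\rfloor$. By \eqref{regular}, this costs at most $\exp(-m^c)$.

Let $f(x):=|x-v|^{3-D}$, and give $f$ the value $0$ once the walk is killed or stopped. Suppose that $s:=|Y_\tau-v|\ge r$ at a stopping time $\tau$. Apply Lemma \ref{lem:couple} with $k=\lceil s^{1/10D}\rceil$. End this \emph{move} when $Y'$ leaves $B(0,\eps s)$, when $Y$ leaves $B(Y_\tau,2\eps s)$, or when $Y$ is killed or stopped. Here $\eps=\eps(D)$ is a small constant.

Let $Z$ be the exit point of $Y'$. On the event that $Y'$ is alive at the exit, the law of $Z$ is invariant under signed permutations, and $\eps s\le|Z|\le\eps s+1$. Since $\Delta f(x)=-(D-3)|x-v|^{-2}f(x)$, Taylor's formula gives
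\[
\EE\big(f(Y_\tau+Z);\ Y'\text{ alive}\bigm|\text{past}\big)\le(1-c\eps^2+C\eps^3)\,f(Y_\tau).
\]
We fix $\eps$ so that this factor is less than one.

Replacing $Y_\tau+Z$ by the position of $Y$ at the end of the move causes a relative error $Ck^2/s$ when the coupling succeeds. The conditional probability that the coupling fails, or that $Y'$ is not $k$-regular throughout its ball, is at most
\[
5^{-k}+\lambda k^{D+2}+Cs^D\exp(-k^c/2).
\]
This tends to zero as $s\to\infty$, because $\lambda\le s^{-1/2}$. On that event $f$ is still at most $Cf(Y_\tau)$. Hence, for $m\ge m_0$, the values of $f$ at the ends of successive moves form a supermartingale until $|Y-v|<r$.

Start the moves at time $0$ if $|v|\ge R/2$, and otherwise at the first time that $|Y|\ge R$. In both cases the initial distance from $v$ is at least $m/3$. The walk cannot visit $v$ before some move has ended with $|Y-v|<r$. So the probability to be estimated is at most
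\[
(3r/m)^{D-3}+C\exp(-m^c)\le Cm^{4-D}\le m^{-p}.
\]

It remains to treat $m<m_0$. Choose $R_1\ge m_0$ with $R_1^{-p}\le m_0^{-p}/4$. By what we have just proved, a visit to $v$ after $|Y|$ has reached $R_1$ has probability at most $m_0^{-p}/4$. By (S), the contribution of the earlier times is at most $(K_0/2)m^{-p}+m_0^{-p}/4$ when $d$ is large. The sum is at most $K_0m^{-p}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:hit}]
For fixed $v$ and $R$, the probability in question is continuous in $\lambda\in[0,1]$. For $\lambda$ bounded away from zero it decays exponentially in $R+|v|$, uniformly in $\lambda$. So $K$ is finite and continuous on $(0,1]$.

For $\lambda=1$ the walk dies at its first discovery, so $K(1)\le2^p\le K_0$. By Lemma \ref{lem:boot}, $K$ takes no value in $(K_0,2K_0]$. Thus $K\le K_0$ on $(0,1]$, and we let $\lambda\downarrow0$.
\end{proof}

\section{Proof of the diffusive limit}\label{s:clt}

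From now on $\lambda=0$, the dimension $d\ge d_0$ is fixed, and constants may depend on $d$. Hypothesis (H) holds, so all of Section \ref{s:calm} is available. An event holds \emph{with high probability} if its complement has probability $O(t^{-a})$ for every $a>0$. Put $\eps:=1/100$.

\subsection{Time spent in traps, and concatenation}

We first show that, with high probability,
\begin{equation}\label{height}
\max_{v\in B(0,4t)}N_\infty(v)\le\exp\big(C\sqrt{\log t}\,\big).
\end{equation}
Apply \eqref{crowd} with a scale $L$ of order $\sqrt{\log t}$. With high probability, every $v\in B(0,4t)$ is then within distance $L$ of a site that is never visited. Iterating Lemma \ref{lem:occ}(b) with $h=(\log t)^2$ along a path to that site gives $N_\infty(v)\le(20d)^{CL}h$. This proves \eqref{height}.

\begin{lemma}\label{lem:concat}
For $s\le t$ there is a copy $X'$ of the walk, independent of $(X_0,\dots,X_s)$, such that with high probability, for all $u\le t$,
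\[
|X_{s+u}-X_s-X'_u|\le t^\eps,\qquad|\mathcal R_{s+u}-\mathcal R_s-\mathcal R'_u|\le t^\eps .
\]
Here $\mathcal R'$ is the range of $X'$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:couple} with $\tau=s$ and with $k$ a large power of $\log t$. By \eqref{regular}, both walks are $k$-regular throughout $B(0,4t)$ with high probability. By Lemma \ref{lem:couple}(c) and \eqref{height}, their exceptional periods last at most $Ck^{D+1}\exp(C\sqrt{\log t})=t^{o(1)}$ steps in total. Outside these periods, the positions and the ranges have identical increments.
\end{proof}

Apply the lemma next to $X'$, with new auxiliary randomness, and continue in this way. We obtain the following.
\begin{itemize}
\item[(C)] For $s\le t$, with high probability the path of $X$ up to time $t$ is uniformly within $C(t/s)t^\eps$ of a concatenation of independent copies of $(X_0,\dots,X_s)$. The range $\mathcal R_t$ is within the same distance of the sum of the ranges of the pieces, the last of which may be incomplete.
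\end{itemize}
All these quantities are bounded by $Ct$. So the error bounds also hold in every $L^q$.

\subsection{Variance, invariance principle and range}

Use (C) with $s=\lfloor t^{1/3}\rfloor$. The displacements of the pieces are independent, symmetric and bounded by $s$. The Marcinkiewicz--Zygmund inequality gives
\begin{equation}\label{moment}
\|X_t\|_q\le C_q\big(\sqrt{ts}+(t/s)t^\eps\big)\le C_q\,t^{0.7}.
\end{equation}

\emph{Variance.}
Put $\phi(t):=(\EE|X_t|^2/t)^{1/2}$. For $t^{0.6}\le s\le t^{0.7}$, (C) and \eqref{moment} give
\[
\big|\sqrt t\,\phi(t)-\sqrt t\,\phi(s)\big|\le C\big((t/s)t^\eps+s^{0.7}\big)\le Ct^{0.49}.
\]
If $t\le t'\le t^{1.1}$, the choice $s=\lfloor t^{0.68}\rfloor$ is allowed for both $t$ and $t'$. Hence $|\phi(t)-\phi(t')|\le Ct^{-0.01}$, and $\phi$ has a finite limit, which we write as $\sigma\sqrt d$.

Lemma \ref{lem:concat} also gives $|\phi(2t)-\phi(t)|\le Ct^{\eps-1/2}$. If $\sigma$ were zero, summing this estimate would yield $\EE|X_t|^2\le Ct^{2\eps}$ for all $t$. On the other hand, by \eqref{green} and \eqref{height}, the expected time spent by $Y$ in $B(0,t^{1/6})$ before time $t$ is at most $t^{5/6+o(1)}$. So $\EE|X_u|^2\ge ct^{1/3}$ for some $u\le t$. Therefore $\sigma>0$.

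By (R1) the covariance matrix of $X_t$ is a multiple of the identity. This proves part (1).

\emph{Invariance principle.}
Use (C) with $s=\lceil t^{0.6}\rceil$. The error is $O(t^{0.41})$. By \eqref{moment} and a union bound, with high probability no piece moves farther than $t^{0.45}$ from its starting point. The displacements of the pieces are independent, identically distributed and centred, with covariance $(\sigma^2+o(1))s$ times the identity. By \eqref{moment} they satisfy Lindeberg's condition on the scale $\sqrt t$. Donsker's theorem for triangular arrays gives part (2).

\emph{Range.}
Put $\psi(t):=\EE\mathcal R_t/t$. By (C), $|\psi(t)-\psi(s)|\le Ct^{-0.3}$ for $t^{0.6}\le s\le t^{0.7}$. As before, $\psi$ has a limit $\varrho$.

Lemma \ref{lem:concat} gives $|\psi(2t)-\psi(t)|\le Ct^{\eps-1}$. So $\varrho=0$ would imply $\EE\mathcal R_t\le Ct^\eps$, whereas \eqref{height} gives $\mathcal R_t\ge t^{1-o(1)}$ with high probability. Thus $\varrho>0$.

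Finally, (C) with $s=\lceil t^{0.6}\rceil$ and Hoeffding's inequality show that $|\mathcal R_t-t\psi(s)|\le t^{0.9}$ with high probability. The Borel--Cantelli lemma gives part (3), and Theorem \ref{thm:main} is proved.\qed

\section*{Appendix: Proof of Lemma \ref{lem:enter}}

Define the \emph{depth} of a site $x$ as $|y|-|x-y|$. Let $h_0$ be a large constant depending only on $D$, and put $h_i:=h_0(1+1/400D)^i$. We steer the walk in stages, and stop as soon as it reaches $B(y,|y|/8)$.

A step towards $y$ along a largest coordinate of $y-x$ gains depth at least $c$. By (S), the walk therefore reaches depth $h_0$ in at most $Ch_0$ such steps, with probability at least some $p_0=p_0(D)>0$.

Suppose that at a stopping time $\tau$ the walk has depth at least $h_i$ and is at distance $a>|y|/8$ from $y$. Then $a>h_i/8$. Let $u$ be the unit vector pointing from $Y_\tau$ to $y$, and put $r:=h_i/(50\sqrt D)$.

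Let $Z$ be the exit point from $B(0,r)$ of an independent copy $Y'$, ignoring killing for the moment. By symmetry, $u\cdot Z$ has a symmetric law and $\EE(u\cdot Z)^2=\EE|Z|^2/D$. Since $r\le|Z|\le r+1$,
\[
\PP\big(u\cdot Z\ge r/(2\sqrt D)\big)\ge c_1=c_1(D)>0 .
\]
On this event
\[
|Y_\tau+Z-y|^2\le a^2-\frac{ar}{\sqrt D}+(r+1)^2\le a^2-\frac{ar}{2\sqrt D},
\]
so the depth increases by at least $h_i/200D$.

Couple $Y$ with $Y'$ by Lemma \ref{lem:couple}, with $k=\lceil h_i^{1/10}\rceil$. If the coupling succeeds, $Y$ keeps positive depth during this stage and reaches depth $h_{i+1}$.

If all stages so far have succeeded, both projections have stayed in $B(0,Ch_i)$, which has fewer than $L^{40}$ sites. So $\mathrm P(L^{40})$ applies. The probability that the earlier stages succeed but the coupling fails, or a walk is killed, is at most
\[
\delta_i:=Ch_i^D\exp(-ch_i^c)+L^{-70}.
\]
Let $p_i$ be the probability that the walk reaches depth $h_i$, or the target ball, in this way. Then
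\[
p_{i+1}\ge c_1p_i-\delta_i .
\]

The quantity $p_0(c_1/2)^{i+1}$ is at least $ch_i^{-C_1/2}$, for a constant $C_1$ depending only on $D$. Since $h_i\le|y|$ and $|y|^{C_1}\le L$, it exceeds $\delta_i$ once $h_i$ is larger than a constant $h_*$. We also take $h_*$ so large that $k\ge k_0$ and $3k^2\le h_i/400D$ when $h_i>h_*$.

For the finitely many stages with $h_i\le h_*$, we use (S) in place of Lemma \ref{lem:couple}. Simple random walk needs no coupling, because of its Markov property. So for these stages $\delta_i$ can be made as small as we like by taking $d$ and $\rho_0$ large.

By induction, $p_i\ge p_0(c_1/2)^i$ for all $i$. The target ball has been reached by the time $h_i\ge|y|$. This has probability at least $c|y|^{-C_1/2}\ge|y|^{-C_1}$.\qed

\begin{thebibliography}{99}

\bibitem{APP}
D.~Amit, G.~Parisi, L.~Peliti:
Asymptotic behavior of the `true' self-avoiding walk.
{\sl Phys.\ Rev.\ B} {\bf 27}: 1635--1645 (1983)

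\bibitem{BSZ}
E.~Bolthausen, A.-S.~Sznitman, O.~Zeitouni:
Cut points and diffusive random walks in random environment.
{\sl Ann.\ Inst.\ H.\ Poincar\'e Probab.\ Statist.} {\bf 39}: 527--555 (2003)

\bibitem{CG}
G.~Cannizzaro, H.~Giles:
An invariance principle for the 2d weakly self-repelling Brownian polymer.
arXiv:2403.06730 (2024)

\bibitem{EK}
D.~Elboim, G.~Kozma:
Once-reinforced random walk in high dimensions.
arXiv:2601.17972 (2026)

\bibitem{ES}
D.~Elboim, A.~Sly:
Infinite cycles in the interchange process in five dimensions.
arXiv:2211.17023 (2022)

\bibitem{HTV}
I.~Horv\'ath, B.~T\'oth, B.~Vet\H o:
Diffusive limit for the myopic (or ``true'') self-avoiding random walk in $d\ge3$.
arXiv:1004.4262 (2010)

\bibitem{HTV2}
I.~Horv\'ath, B.~T\'oth, B.~Vet\H o:
Diffusive limits for ``true'' (or myopic) self-avoiding random walks and self-repellent Brownian polymers in $d\ge3$.
{\sl Probab.\ Theory Related Fields} {\bf 153}: 691--726 (2012)

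\bibitem{KSL}
S.~Koenig, B.~Szymanski, Y.~Liu:
Efficient and inefficient ant coverage methods.
{\sl Ann.\ Math.\ Artif.\ Intell.} {\bf 31}: 41--76 (2001)

\bibitem{KMMP}
E.~Kosygina, L.~Mar\^ech\'e, T.~Mountford, J.~Peterson:
Functional limit theorems for self-interacting random walks.
arXiv:2610.28935 (2026)

\bibitem{Ng}
T.-M.~Nguyen:
``True'' self-avoiding walks on general trees.
arXiv:2604.24389 (2026)

\bibitem{OP}
S.~P.~Obukhov, L.~Peliti:
Renormalisation of the ``true'' self-avoiding walk.
{\sl J.\ Phys.\ A} {\bf 16}: L147--L151 (1983)

\bibitem{PP}
L.~Peliti, L.~Pietronero:
Random walks with memory.
{\sl Riv.\ Nuovo Cimento} {\bf 10}: 1--33 (1987)

\bibitem{Sl}
G.~Slade:
The diffusion of self-avoiding random walk in high dimensions.
{\sl Commun.\ Math.\ Phys.} {\bf 110}: 661--683 (1987)

\bibitem{T95}
B.~T\'oth:
The `true' self-avoiding walk with bond repulsion on $\Z$: limit theorems.
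{\sl Ann.\ Probab.} {\bf 23}: 1523--1556 (1995)

\bibitem{TV}
B.~T\'oth, B.~Valk\'o:
Superdiffusive bounds on self-repellent Brownian polymers and diffusion in the curl of the Gaussian free field in $d=2$.
{\sl J.\ Stat.\ Phys.} {\bf 147}: 113--131 (2012)

\bibitem{TW}
B.~T\'oth, W.~Werner:
The true self-repelling motion.
{\sl Probab.\ Theory Related Fields} {\bf 111}: 375--452 (1998)

\end{thebibliography}
\end{document}
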